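# Descent–Ascent Games and Low-Temperature Analyticity of the XY Model and of U(1) Lattice Gauge Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy, the spontaneous magnetization and the correlation functions of the classical XY model on $\mathbb Z^d$, $d\ge3$, are analytic at all sufficiently low temperatures. The same holds for the free energy and the Wilson loops of $U(1)$ lattice gauge theory at weak coupling in $d\ge4$. Both results follow from a zero-free sector of complex inverse temperatures that does not depend on the volume. We write the model as a mixture of complex Gaussians, each defining a convex–concave game between the real and imaginary parts of the field. The coupling between the two players cancels in the contraction estimate, so the games stay nondegenerate under the large couplings that vortices require. The complex mixture is then identified with the steady state of a Wasserstein contraction.

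## 1 Introduction

A lattice system has no phase transition in a range of temperatures if its free energy is analytic there. For the Ising model, contour expansions prove this at low temperature. When a continuous symmetry is broken, spin waves have no gap, correlations decay only polynomially, and such expansions are unavailable. The basic example is the XY model in three dimensions. To our knowledge, analyticity of its free energy has not been proved at any temperature in the ordered phase.

We treat spin and gauge models together. Fix $0\le p\le d-3$ and $\Lambda=[-N,N]^d$. Attach an angle to each $p$-cell of $\Lambda$, equal to zero on $\partial\Lambda$. Let $\mathbf d$ be the coboundary operator, and let $E$ be the set of $(p+1)$-cells of $\Lambda$ not contained in $\partial\Lambda$. With $d\theta$ the normalized Haar measure, set
$$
Z_\Lambda(\beta,m)=\int\cos(m\cdot\mathbf d\theta)\prod_{e\in E}e^{-\beta V((\mathbf d\theta)_e)}\,d\theta,\qquad m\in\mathbb Z^E. \tag{1.1}
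$$
The partition function is $Z_\Lambda(\beta)=Z_\Lambda(\beta,0)$. For $V=1-\cos$, the case $p=0$ is the XY model and $p=1$ is $U(1)$ gauge theory with the Wilson action. We show that, in a fixed sector around the large positive $\beta$,
$$
Z_\Lambda(\beta)\ne0\qquad\text{and}\qquad|Z_\Lambda(\beta,m)|\le|Z_\Lambda(\beta)|.
$$

We borrow the language of min-max flows from Conger, Hoffmann, Mazumdar and Ratliff [6]. In a convex–concave game the coupling drops out of the contraction estimate, however strong it is. Contraction in Wasserstein distance then produces the equilibrium, with no need for an energy that decreases along the flow.

Both steps have analogues here. The real part of a complex quadratic action is a zero-sum energy, and the imaginary part of its matrix is the coupling. The cancellation lets us add imaginary couplings far larger than the available convexity. A vortex loop can then be represented at a cost polynomial in its area, whereas a small perturbation would cost an exponential of the area. The parameters of these games carry a complex weight, and we control it by constructing a contraction that has it as steady state. We need only the quadratic case of the cancellation, which is classical linear algebra, and we invoke no theorem from [6].

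### 1.1 Related Literature

**The ordered phase.** Long-range order for $d\ge3$ is due to Fröhlich, Simon and Spencer [10]. The Coulomb phase of the gauge theory is due to Guth [15] and Fröhlich and Spencer [11]. Low-temperature series are known to be asymptotic [4, 14], and Balaban developed a renormalization group expansion for $N$-vector models [2]. An asymptotic expansion at $\beta=\infty$ does not give analyticity at finite $\beta$. Dario and Wu [8] obtained sharp correlation asymptotics for the Villain model.

**Analyticity.** The closest result is that of D'Alimonte and Lammers [7], who prove that the XY free energy is analytic on the disordered interval $[0,\beta_c(d))$. Lee–Yang theorems apply in a nonzero external field [18]. Small gradient perturbations of the Gaussian free field, which have no vortices, are treated by renormalization in [5, 12].

**Complex weights.** Descent–ascent on the real part of a holomorphic action, with noise for the minimizing player, is the complex Langevin equation [20]. Salcedo [21] proposed a Gibbs sampler in which each complex conditional law is replaced by a positive one on the complexified space. The dynamics of Section 5 are of this kind. Liu, Wang, Yin and Yu [19] deduce zero-freeness from the convergence of complex Markov chains in a discrete setting.

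**Representations.** Writing the XY weight as a mixture of Villain weights is a known device [1]. We need a complex mixture with compact support. Our expansion of the vortex gas follows [3, 8, 11]. The calculus of complex Gaussians in Section 6 is that of the oscillator semigroup [16].

### 1.2 Contributions

**Theory.**

1. We prove a zero-free criterion for mixtures of complex Gaussians that is independent of the number of variables and assumes no spatial decay (Theorem 3.1).
2. We obtain a zero-free sector for (1.1) without reflection positivity or correlation inequalities (Theorem 3.2).

**Application.**

1. The XY model in $d\ge3$ and $U(1)$ gauge theory in $d\ge4$ have analytic free energy and correlations for all large $\beta$.
2. The classification of translation-invariant XY Gibbs states in [9] holds at every large $\beta$, with no exceptional set.

We do not treat the planar XY model or non-abelian models, and our threshold is not claimed to be the critical point.

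### 1.3 Paper Structure

Section 2 fixes notation, Section 3 states the results, and Section 4 derives the thermodynamic consequences. Section 5 proves the contraction. Section 6 studies the quadratic games, and Section 7 applies them to the lattice model. Appendix A contains three elementary lemmas.

## 2 Preliminaries

The product $x\cdot y=\sum_ex_ey_e$ is bilinear. The symbol $\|\cdot\|$ denotes the operator norm of a matrix or the total variation of a measure. Constants $c,C>0$ depend only on $d$ and $V$.

A cell of a box is *interior* if it is not contained in the boundary of the box. All cochains are supported on interior cells of $\Lambda$. We have $\|\mathbf d\|^2\le4d$, because $\mathbf d^*\mathbf d+\mathbf d\mathbf d^*$ is minus the lattice Laplacian on $\mathbb Z^d$.

**Definition 2.1 (Convex–concave matrices).** For $R\ge1$, let $\mathcal Y(R)$ be the set of complex symmetric matrices $Y$ with $\operatorname{Re}Y\succeq R^{-1}I$ and $\|Y\|\le R$. We write $G_Y(x)=e^{-x\cdot Yx/2}$.

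**Definition 2.2 (Admissible pair).** Let $D\subset\mathbb C$ be a closed disc, and let $\nu$ be a complex measure such that $\{0\}\cup\operatorname{supp}\nu$ lies in the interior of $D$. Put
$$
\kappa=\frac{\operatorname{radius}(D)}{\operatorname{dist}(\{0\}\cup\operatorname{supp}\nu,\ \partial D)}\ge1 .
$$
The pair $(D,\nu)$ is *admissible* if $\|\nu\|\le10^{-5}\kappa^{-5}$.

**Definition 2.3 (Charges).** For $a\in\mathbb R^E$, let $S_a\Psi(x)=\Psi(x+a)$. The *electric charge* with vector $a$ is multiplication by $\cos(a\cdot x)$. The *magnetic charge* with vector $a$ is $\frac12(S_a+S_{-a})$, which multiplies the Fourier transform by $\cos(a\cdot\xi)$.

Charges of the same type commute. Charges of different types with vectors $a,a'$ commute if $a\cdot a'\in2\pi\mathbb Z$.

Throughout, $M=6300$. For an even periodic function $W(\eta)=\sum_{k\ge0}W_k\cos k\eta$, we put $\|W\|_*=\sum_{k\ge1}k^{4M}|W_k|$.

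## 3 Main Results

### 3.1 Assumptions

**Assumption 1.** The pairs $(D_i,\nu_i)$, $1\le i\le n$, are admissible. The function $F$ is holomorphic and has no zeros on a neighborhood of $D=\prod_iD_i$, and $F^{-2}$ is affine in each variable separately.

**Assumption 2.** The potential $V:\mathbb R\to[0,\infty)$ is even, $2\pi$-periodic and real analytic. It vanishes exactly on $2\pi\mathbb Z$, and $V''(0)=1$.

### 3.2 The Coupled Dynamics

**Theorem 3.1.** *Let Assumption 1 hold, and put $\varrho=\bigotimes_i(\delta_0+\nu_i)$.*

*(a) The integral $\int F\,d\varrho$ is nonzero.*

*(b) There is a probability measure $\pi$ on $D$ such that, for every $g$ holomorphic near $D$,*
$$
\int gF\,d\varrho=\int g\,d\pi\,\int F\,d\varrho .
$$

The measure $\pi$ is the unique steady state of a Markov kernel that contracts a Wasserstein distance by the factor $1/2$, for every $n$.

### 3.3 The Lattice Model

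**Theorem 3.2.** *Let $0\le p\le d-3$ and let Assumption 2 hold. There are $\beta_0,\delta>0$, depending only on $d$ and $V$, such that the following hold for every $\Lambda=[-N,N]^d$ and every $\beta$ in*
$$
\mathcal S=\{\beta\in\mathbb C:\ |\beta|>\beta_0,\ |\arg\beta|<\delta\}.
$$

*(a) $Z_\Lambda(\beta)\ne0$.*

*(b) $|Z_\Lambda(\beta,m)|\le|Z_\Lambda(\beta)|$ for all $m\in\mathbb Z^E$.*

## 4 Application: Thermodynamics at Low Temperature

**Corollary 4.1.** *In the setting of Theorem 3.2:*

*(a) The free energy $f(\beta)=\lim_N|\Lambda|^{-1}\log Z_\Lambda(\beta)$ extends holomorphically from $(\beta_0,\infty)$ to $\mathcal S$.*

*(b) If $V=1-\cos$, then for every finitely supported $m$ the correlation $\lim_NZ_\Lambda(\beta,m)/Z_\Lambda(\beta)$ exists and is holomorphic on $\mathcal S$. This includes the spontaneous magnetization for $p=0$ and all Wilson loops for $p=1$.*

*Proof.* The sector is simply connected, so $\log Z_\Lambda$ has a holomorphic branch that is real on the real axis. Expanding $V=\sum_kV_k\cos k\eta$ and using Theorem 3.2(b) gives
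$$
|\partial_\beta\log Z_\Lambda|\le|E|\sum_k|V_k|.
$$
Thus $|\Lambda|^{-1}\log Z_\Lambda$ is locally bounded, uniformly in $N$. It converges for real $\beta$, and Vitali's theorem gives (a).

The ratios in (b) are holomorphic and bounded by one. For real $\beta$ they are monotone in $N$ by Ginibre's inequality [13], so Vitali's theorem applies again. For a Wilson loop, take $m$ to be a spanning surface. For the magnetization, the same argument applies to $\cos\theta_0$, since $\theta_0=m\cdot\mathbf d\theta$ for a path $m$ from $\partial\Lambda$ to the origin. ∎

Fröhlich and Pfister [9] proved the following for the XY model. At every temperature where $f$ is continuously differentiable, the extremal translation-invariant Gibbs states form a single orbit of the rotation group. By Corollary 4.1(a), this applies at every $\beta>\beta_0$.

## 5 Coupled Dynamics (Proof of Theorem 3.1)

Let $\mathcal A$ be the algebra of functions holomorphic near $D$, and put $\varrho_i=\delta_0+\nu_i$. Each coordinate responds to the others through its complex conditional law. We show that this law has a positive representative that depends weakly on the other coordinates. In one-variable formulas, the other coordinates are fixed in their discs and omitted.

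**Lemma 5.1 (Conditional laws).** *Put $\varepsilon_i=1/(16\kappa_i^2)$. The integral $\int F\,d\varrho_i$ never vanishes, and the measure $\mu_i=F\nu_i/\int F\,d\varrho_i$ satisfies $\|\mu_i\|\le\varepsilon_i^2/100$.*

*Proof.* The function $F^{-2}$ is either constant in $\tau_i$ or has a single zero $\tau_*\notin D_i$. In the second case, for $\sigma\in\operatorname{supp}\nu_i$,
$$
\Big|\frac{F(\sigma)}{F(0)}\Big|^2=\frac{|\tau_*|}{|\tau_*-\sigma|}\le1+\frac{|\sigma|}{|\tau_*-\sigma|}\le1+2\kappa_i .
$$
In both cases $\int|F/F(0)|\,d|\nu_i|\le2\cdot10^{-5}\kappa_i^{-4}$. Both claims follow, since $\kappa_i^{-4}=256\varepsilon_i^2$. ∎

Define $H_i:\mathcal A\to\mathcal A$ by
$$
H_ig=\frac{\int gF\,d\varrho_i}{\int F\,d\varrho_i}=g(0)+\int\big(g(a)-g(0)\big)\,\mu_i(da).
$$
By Fubini's theorem,
$$
\int(H_ig)F\,d\varrho=\int gF\,d\varrho. \tag{5.1}
$$

We now change coordinates. Map $D_i$ affinely onto the unit disc. Let $u_0$ be the image of $0$, and apply $u\mapsto\zeta=(u-u_0)/(1-\bar u_0u)$. On the support of $\nu_i$,
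$$
1-|\zeta|^2=\frac{(1-|u|^2)(1-|u_0|^2)}{|1-\bar u_0u|^2}\ge\frac1{4\kappa_i^2}.
$$
We may therefore assume that $D_i$ is the unit disc and that $\nu_i$ is supported in $\{|\zeta|\le1-2\varepsilon_i\}$.

The state space is the torus $\mathbb T=\prod_i\{|\zeta_i|=1-\varepsilon_i\}$. Write $\zeta_i=(1-\varepsilon_i)e^{2\pi\mathrm it_i}$, and use the metric
$$
\operatorname{dist}(\zeta,\zeta')=\max_i\frac{2\pi}{\varepsilon_i}|t_i-t_i'|_{\mathbb R/\mathbb Z}.
$$
Let $\mathscr W_2$ be the corresponding Wasserstein distance.

**Lemma 5.2 (Positive response).** *For $u=(1-\varepsilon_i)e^{2\pi\mathrm it}$, put*
$$
h_i(t;\zeta)=\int\frac a{u-a}\,\mu_i(da).
$$
*Then $|h_i|\le\varepsilon_i/100$. Moreover, $1+2\operatorname{Re}h_i$ is a probability density on $[0,1]$, and*
$$
H_ig=\int_0^1g(u)\,(1+2\operatorname{Re}h_i)\,dt\qquad\text{for all }g\in\mathcal A.
$$

*Proof.* The bound follows from Lemma 5.1 and $|u-a|\ge\varepsilon_i$. Cauchy's formula gives
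$$
\int_0^1g(u)\,dt=g(0),\qquad\int_0^1g(u)\frac a{u-a}\,dt=g(a)-g(0).
$$
On the circle, $\bar h_i$ is a series in strictly positive powers of $u$, so $\int g\bar h_i\,dt=0$. This proves the identity. Taking $g=1$ shows that the total mass is one. ∎

Let $K_i$ be the Markov kernel on $\mathbb T$ that resamples coordinate $i$ from this density, and put $K=K_1\cdots K_n$.

**Proposition 5.3 (Contraction).** *For all probability measures $\gamma,\gamma'$ on $\mathbb T$,*
$$
\mathscr W_2(\gamma K,\gamma'K)\le\tfrac12\mathscr W_2(\gamma,\gamma').
$$

*Proof.* The function $h_i(t;\cdot)$ is holomorphic near the closed unit polydisc. If $\zeta\in\mathbb T$ and $|v_j|\le\varepsilon_j$ for all $j$, then $\zeta+sv$ lies in that polydisc for $|s|\le1$. By Cauchy's estimate, the derivative of $h_i$ in the direction $v$ has modulus at most $\varepsilon_i/100$. Integrating along a shortest path in $\mathbb T$ gives
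$$
|h_i(t;\zeta)-h_i(t;\zeta')|\le\frac{\varepsilon_i}{100}\operatorname{dist}(\zeta,\zeta').
$$
Hence the two distribution functions of the new $t_i$ differ by at most $\varepsilon_i\operatorname{dist}(\zeta,\zeta')/50$. Both densities are at least $1/2$, so the quantile functions differ by at most twice this amount. Under the quantile coupling, the new coordinates satisfy
$$
\frac{2\pi}{\varepsilon_i}|t_i-t_i'|\le\frac{2\pi}{25}\operatorname{dist}(\zeta,\zeta')\le\frac12\operatorname{dist}(\zeta,\zeta').
$$
No update increases the distance, and each coordinate is updated once. A full sweep therefore reduces the distance by at least half, almost surely. ∎

*Proof of Theorem 3.1.* By Banach's fixed point theorem, $K$ has a unique steady state $\pi$, and
$$
\mathscr W_2(\delta_\zeta K^k,\pi)\le2^{-k}\operatorname{diam}\mathbb T.
$$
Put $H=H_1\cdots H_n$. For $g\in\mathcal A$, Lemma 5.2 gives $H^kg=K^kg$ on $\mathbb T$. Since $g$ is Lipschitz, $H^kg\to\int g\,d\pi$ uniformly on $\mathbb T$. By the maximum principle, the convergence is also uniform on $\prod_i\{|\zeta_i|\le1-\varepsilon_i\}$, which contains the support of $\varrho$. Iterating (5.1) and passing to the limit proves (b).

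For $g=1/F$, the left side of (b) equals $\prod_i(1+\nu_i(D_i))\ne0$. This proves (a). ∎

## 6 Competitive Setting: Gaussians with Charges

We verify Assumption 1 for Gaussians perturbed by electric and magnetic charges. The main point is that $F$ has no zeros on very large discs.

**Lemma 6.1 (Cancellation of the coupling).** *Let $Y=A+\mathrm iB$, where $A,B$ are real symmetric and $A\succeq\lambda I$ with $\lambda>0$. Then $Y$ is invertible, and*
$$
\|Y^{-1}\|\le\lambda^{-1},\qquad\operatorname{Re}Y^{-1}\succeq\lambda\|Y\|^{-2}I .
$$
*In particular, $Y\in\mathcal Y(R)$ implies $Y^{-1}\in\mathcal Y(R^3)$.*

*Proof.* For $z=x+\mathrm iy$, consider the zero-sum energy
$$
\operatorname{Re}\tfrac12z\cdot Yz=\tfrac12x\cdot Ax-x\cdot By-\tfrac12y\cdot Ay .
$$
Descent in $x$ and ascent in $y$ give $\dot x=-Ax+By$ and $\dot y=-Bx-Ay$, that is, $\dot z=-Yz$. The terms containing $B$ cancel:
$$
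\tfrac12\tfrac d{dt}|z|^2=-x\cdot Ax-y\cdot Ay\le-\lambda|z|^2 .
$$
Thus $\|e^{-tY}\|\le e^{-\lambda t}$, and $Y^{-1}=\int_0^\infty e^{-tY}dt$ has norm at most $1/\lambda$. The second bound follows from $\operatorname{Re}Y^{-1}=(Y^{-1})^*AY^{-1}$. ∎

For $R\ge10$, define
$$
r=\frac1{2R^2},\qquad D(R)=\{\tau:|\tau-R^3|\le R^3+r\}.
$$

**Lemma 6.2 (Adding a large coupling).** *Let $Y\in\mathcal Y(R)$. Let $a_\alpha$ be real vectors with $\sum a_\alpha a_\alpha^\top\preceq RI$, and let $\tau_\alpha\in D(R)$. Put $T=\sum\tau_\alpha a_\alpha a_\alpha^\top$. Then $Y+T$ and its inverse belong to $\mathcal Y(R^{15})$.*

*Proof.* We have $\operatorname{Re}T\succeq-(2R)^{-1}I$ and $\|T\|\le3R^4$. Hence $Y+T\in\mathcal Y(R^5)$, and Lemma 6.1 applies. ∎

**Lemma 6.3 (Charges as Gaussian mixtures).** *There is an absolute constant $R_*\ge10$ with the following property. If $R\ge R_*$ and $|z|\le R^{-28}$, there is an admissible pair $(D(R),\nu)$ such that*
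$$
1+z\cos X=\int e^{-\tau X^2/2}\,(\delta_0+\nu)(d\tau)\qquad\text{for all }X\in\mathbb R .
$$

*Proof.* Take $\nu=z\,\omega_{r/2}$ from Lemma A.1, so that $\|\nu\|\le CR^{-26}$ with $C$ absolute. If $|\tau|\le1$ and $\operatorname{Re}\tau\ge-r/2$, then
$$
|\tau-R^3|^2\le1+R^3r+R^6\le(R^3+3r/4)^2 .
$$
Thus $\kappa\le2R^3/(r/4)=16R^5$, and the pair is admissible for large $R$. ∎

**Proposition 6.4 (Correlation bound).** *Let $\mathcal G\subset\mathbb R^E$ be a subspace, and write $\mathcal I(\Psi)=\int_{\mathcal G}\Psi$. Let $(D_0,\nu)$ be admissible, and let $R_1\ge R_*$. Let $Y_0$ be a symmetric matrix such that $Y_0+\operatorname{diag}\tau$ and its inverse lie in $\mathcal Y(R_1)$ for all $\tau\in D_0^E$. Put*
$$
\Psi_0=\int G_{Y_0+\operatorname{diag}\tau}\prod_{e\in E}(\delta_0+\nu)(d\tau_e). \tag{6.1}
$$
*Let $\mathsf C_\alpha$ be finitely many commuting charges with vectors $a_\alpha$, and suppose that $z_\alpha\in\mathbb C$ satisfy*
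$$
|z_\alpha|^{1/M}<R_1^{-1},\qquad\sum_\alpha|z_\alpha|^{1/M}a_\alpha a_\alpha^\top\preceq I. \tag{6.2}
$$
*Then $\Psi=\prod_\alpha(1+z_\alpha\mathsf C_\alpha)\Psi_0$ satisfies*
$$
|\mathcal I(\cos(a\cdot x)\Psi)|\le|\mathcal I(\Psi)|\qquad\text{for all }a\in\mathbb R^E.
$$

*Proof.* We (i) order the charges by size, (ii) write $\Psi$ as a Gaussian mixture, and (iii) apply Theorem 3.1.

(i) Discard the charges with $z_\alpha=0$, and set $R_j=R_1^{15^{j-1}}$ for $j\ge-1$. Electric charges receive odd levels and magnetic charges even levels. The level of $\alpha$ is the least $j\ge1$ of the correct parity such that $|z_\alpha|^{1/M}\ge R_j^{-1}$.

By minimality, or by (6.2) if $j\le2$, we have $|z_\alpha|^{1/M}<R_{j-2}^{-1}=R_j^{-1/225}$. Since $M=225\cdot28$, the charges of level $j$ satisfy
$$
|z_\alpha|\le R_j^{-28},\qquad\sum_{\text{level }j}a_\alpha a_\alpha^\top\preceq R_jI .
$$
Lemma 6.3 gives each of them a variable $\tau_\alpha\in D(R_j)$ and an admissible measure. Put $T_j=\sum_{\text{level }j}\tau_\alpha a_\alpha a_\alpha^\top$.

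(ii) Because the charges commute, we may apply them in order of increasing level. Suppose that $Y,Y^{-1}\in\mathcal Y(R_j)$. If $j$ is odd, level $j$ turns $G_Y$ into a mixture of the functions $G_{Y+T_j}$. If $j$ is even, we apply Lemma 6.3 to the Fourier transform and obtain a mixture of the functions
$$
(\det Y)^{-1/2}\det(Y^{-1}+T_j)^{-1/2}\,G_{(Y^{-1}+T_j)^{-1}}.
$$
The square roots are the holomorphic branches defined by Gaussian integration. By Lemma 6.2, in both cases the new matrix and its inverse lie in $\mathcal Y(R_{j+1})$. In particular, all the Gaussians decay uniformly, which justifies the exchanges of integrals.

By induction,
$$
\Psi=\int c(\tau)\,G_{Y(\tau)}\,\varrho(d\tau).
$$
Here $\tau$ collects all the variables, including those in (6.1), and $\varrho$ is their product measure. The functions $c$ and $Y$ are holomorphic near the product of the discs, and there $c\ne0$ and $\operatorname{Re}Y\succ0$.

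(iii) Let $\Pi$ be the orthogonal projection onto $\mathcal G$, and let $Y_{\mathcal G}$ be the restriction of the form $Y$ to $\mathcal G$. Put $F=c\,\mathcal I(G_Y)$. This is a constant multiple of $c\,(\det Y_{\mathcal G})^{-1/2}$, so it is holomorphic and has no zeros.

To compute $F^{-2}$, start from $(U,U')=(I,Y_0+\operatorname{diag}\tau)$. At an odd level replace $U'$ by $U'+T_jU$. At an even level replace $U$ by $U+T_jU'$. By (ii), the identities $Y=U'U^{-1}$ and $c^{-2}=\det U$ persist. Hence, up to a constant factor,
$$
F^{-2}=\det(\Pi Y+I-\Pi)\det U=\det\big(\Pi U'+(I-\Pi)U\big).
$$
Each variable enters at a single step, linearly and through a matrix of rank at most one. The later steps multiply the stacked matrix $(U,U')$ on the left by matrices independent of that variable. The last determinant is therefore affine in each variable, and Assumption 1 holds.

Finally, $\mathcal I(\Psi)=\int F\,d\varrho$ and $\mathcal I(\cos(a\cdot x)\Psi)=\int gF\,d\varrho$, where
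$$
g=\exp\big(-\tfrac12\,\Pi a\cdot Y_{\mathcal G}^{-1}\Pi a\big).
$$
Lemma 6.1 gives $|g|\le1$, and Theorem 3.1(b) completes the proof. ∎

## 7 Lattice Model (Proof of Theorem 3.2)

Write $b=|\beta|\ge1$, assume $|\arg\beta|\le\pi/3$, and put $w=e^{-\beta V}$. We first split $w$ into a periodized Gaussian mixture and a small periodic remainder. The remainder gives electric charges and the periodization gives magnetic ones. They commute because the remainder is periodic.

### 7.1 Spin Waves

**Lemma 7.1 (Single-cell weight).** *There are $\lambda_0>0$ and a closed disc $D_0\subset\{\operatorname{Re}(1+\tau)\ge2\lambda_0\}$, depending only on $V$, with the following property. If $b$ is large and $|\arg\beta|$ is small, then*
$$
w(\eta)=e^{W(\eta)}\sum_{k\in\mathbb Z}\Phi_0\big(\sqrt b\,(\eta+2\pi k)\big),\qquad\Phi_0(x)=\gamma_0\int e^{-(1+\tau)x^2/2}(\delta_0+\nu)(d\tau).
$$
*Here $\gamma_0\ne0$, the pair $(D_0,\nu)$ is admissible, and $W$ is even and $2\pi$-periodic with $\|W\|_*\le e^{-b}$.*

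*Proof.* (i) *Unfolding.* Put
$$
\chi(\eta)=\sqrt{\frac b{2\pi}}\int_{-\pi}^\pi e^{-b(\eta-s)^2/2}\,ds,\qquad\Phi(x)=(\chi w)(x/\sqrt b).
$$
The $2\pi$-translates of $\chi$ sum to one, so $w$ is the periodization of $\Phi(\sqrt b\,\cdot)$.

The potential $V$ is holomorphic near some strip $|\operatorname{Im}\eta|\le v_0$, and $V'^2\le CV$ on $\mathbb R$. For $|v|\le v_0$, Taylor's formula gives
$$
-\operatorname{Re}\big(\beta V(u+\mathrm iv)\big)\le-\tfrac b2V(u)+b|V'(u)||v|+Cbv^2\le-\tfrac b4V(u)+Cbv^2 .
$$
Also $|\chi(u+\mathrm iv)|\le e^{bv^2/2}\chi(u)$. For $|u|\le3\pi/2$ we have $V(u)\ge cu^2$ and $\chi(u)\le1$. For $|u|\ge3\pi/2$ we have $\chi(u)\le e^{-bu^2/18}$. Consequently
$$
|\Phi(x+\mathrm iy)|\le e^{-cx^2+Cy^2}\qquad\text{for }|y|\le v_0\sqrt b. \tag{7.1}
$$
Moreover, $\Phi(x)\to e^{-x^2/2}$ pointwise as $b\to\infty$ and $\arg\beta\to0$.

(ii) *Hermite coefficients.* Expand $\Phi=\sum_nc_n\psi_n$ in orthonormal Hermite functions. Only even $n$ occur. For $z=s+\mathrm it$, their generating function (the Bargmann transform) gives
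$$
\Big|\sum_n\frac{c_nz^n}{\sqrt{n!}}\Big|=\pi^{-1/4}e^{|z|^2/2}\Big|\int\Phi(x)\,e^{-(x-\sqrt2s)^2/2+\mathrm i\sqrt2tx}\,dx\Big| .
$$
Shift the contour to height $c'\operatorname{sign}(t)\min(|t|,\sqrt b)$, with $c'>0$ small. By (7.1), the integral is at most
$$
Ce^{-cs^2-c|t|\min(|t|,\sqrt b)}\le Ce^{-\frac c2|z|\min(|z|,\sqrt b)}.
$$
Cauchy's estimate on $|z|=\sqrt n$ and Stirling's formula yield a constant $c_*>0$ such that
$$
|c_n|\le Ce^{-c_*\min(n,\sqrt{bn})}. \tag{7.2}
$$
Fix $L\ge1$ with $c_*L/2\ge\max V+2$, and define $\Phi_0=\sum_{n\le L^2b}c_n\psi_n$.

(iii) *The remainder.* For $n>L^2b$, estimate (7.2) gives $|c_n|\le Ce^{-c_*Lb/2}e^{-c_*\sqrt n/2}$. Every Schwartz seminorm of $\psi_n$ grows polynomially in $n$. Thus the periodization $w_1$ of $(\Phi-\Phi_0)(\sqrt b\,\cdot)$ satisfies
$$
\|w_1\|_{C^k}\le C_kb^ke^{-c_*Lb/2}.
$$
Also $\|1/w\|_{C^k}\le C_kb^ke^{b\max V}$. For large $b$, the function $W=-\log(1-w_1/w)$ is therefore well defined, and $\|W\|_{C^k}\le C_kb^{2k}e^{-2b}$. Taking $k=4M+2$ gives $\|W\|_*\le e^{-b}$ for large $b$. By construction, $w=e^W(w-w_1)$.

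(iv) *The mixture.* Put $\tau(\zeta)=2\zeta/(1-\zeta)$, which maps the open unit disc onto $\{\operatorname{Re}\tau>-1\}$. The Laguerre generating function reads
$$
(1-\zeta)^{-1/2}e^{-(1+\tau(\zeta))x^2/2}=\pi^{1/4}\sum_{n\ge0}(-\zeta)^n\frac{\sqrt{(2n)!}}{2^nn!}\,\psi_{2n}(x).
$$
Let $\rho=e^{-c_*/L}$. By Cauchy's formula on $|\zeta|=\rho$,
$$
\psi_{2n}(x)=\int e^{-(1+\tau)x^2/2}\sigma_n(d\tau),\qquad\|\sigma_n\|\le C(n+1)\rho^{-n},
$$
where $\sigma_n$ is supported on the fixed circle $\tau(\{|\zeta|=\rho\})$. Set
$$
\gamma_0=\pi^{-1/4}c_0,\qquad\nu=\gamma_0^{-1}\sum_{2\le2n\le L^2b}c_{2n}\sigma_n,\qquad D_0=\tau\big(\{|\zeta|\le(1+\rho)/2\}\big).
$$
In this range of $n$, (7.2) gives $|c_{2n}|\rho^{-n}\le Ce^{-c_*n/L}$. By (i), as $b\to\infty$ and $\arg\beta\to0$, we have $\gamma_0\to1$ and $c_{2n}\to0$ for each $n\ge1$. Dominated convergence gives $\|\nu\|\to0$. The disc and the supporting circle are fixed, so the pair is eventually admissible. ∎

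### 7.2 Vortices

Let $\mathcal Q$ be the group of closed integer $(p+2)$-cochains.

We use the Kotecký–Preiss theorem [17], in the form given in [22]. Consider countably many polymers with a symmetric, reflexive incompatibility relation $\not\sim$. Suppose that weights $v$ and a function $A\ge0$ satisfy
$$
\sum_\gamma|v(\gamma)|e^{A(\gamma)}<\infty,\qquad\sum_{\gamma'\not\sim\gamma}|v(\gamma')|e^{A(\gamma')}\le A(\gamma)\quad\text{for all }\gamma.
$$
Then the sum of $\prod v$ over compatible families equals $\exp\sum_\Gamma\phi(\Gamma)\prod_{\gamma\in\Gamma}v(\gamma)$. Here $\Gamma$ runs over clusters, meaning finite multisets connected under $\not\sim$, and $\phi(\Gamma)$ depends only on the multiplicities and incompatibilities. The terms with $\Gamma\not\sim\gamma$ have total modulus at most $A(\gamma)$.

**Lemma 7.2 (Vortex expansion).** *There is $\mu_0=\mu_0(d)$ such that for $\mu\ge\mu_0$, in the convolution algebra $\ell^1(\mathcal Q)$,*
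$$
\sum_{q\in\mathcal Q}e^{-\mu|q|^2}\delta_q=\exp\sum_\Gamma z_\Gamma\,\frac{\delta_{\mathbf dn_\Gamma}+\delta_{-\mathbf dn_\Gamma}}2,\qquad n_\Gamma\in\mathbb Z^E .
$$
*Each $\Gamma$ has an integer size $\ell\ge1$ and a box $B_\Gamma$ supporting $n_\Gamma$, with*
$$
|z_\Gamma|\le\ell e^{-(\mu-\mu_0)\ell},\qquad|n_\Gamma|\le C\ell^2.
$$
*For each cell, at most $C^\ell$ indices $\Gamma$ of size $\ell$ have that cell in $B_\Gamma$.*

*Proof.* Call two $(p+2)$-cells adjacent if they are faces of a common $(p+3)$-cell. A polymer is a nonzero $\gamma\in\mathcal Q$ with connected support. Two polymers are incompatible if their supports overlap or are adjacent. The connected components of a closed cochain are closed, so $\mathcal Q$ is in bijection with the compatible families.

At most $C^\ell$ polymers with $\|\gamma\|_1=\ell$ contain a given cell. Hence the criterion holds with $A(\gamma)=\|\gamma\|_1$ and $v(\gamma)=e^{-\mu_0\|\gamma\|_1}$, for large $\mu_0$. It gives $|\phi(\Gamma)|\le\ell e^{\mu_0\ell}$, where $\ell=\sum_{\gamma\in\Gamma}\|\gamma\|_1$.

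Put $z_\Gamma=\phi(\Gamma)\prod_{\gamma\in\Gamma}e^{-\mu|\gamma|^2}$ and $q_\Gamma=\sum_{\gamma\in\Gamma}\gamma$. The bound on $z_\Gamma$ follows from $|\gamma|^2\ge\|\gamma\|_1$. Apply the theorem to the weights $e^{-\mu|\gamma|^2}$ multiplied by an arbitrary character of $\mathcal Q$. This proves the identity with exponent $\sum z_\Gamma\delta_{q_\Gamma}$, which is invariant under $\Gamma\mapsto-\Gamma$.

The cochain $q_\Gamma$ is supported on interior cells of a box $B_\Gamma\subset\Lambda$ with sides at most $C\ell$. Since $p+2<d$, Lemma A.3 provides $n_\Gamma$.

To count clusters, choose the connected union of the supports, a multiset of roots in it, the sizes of the polymers, and then the polymers. Each choice has at most $C^\ell$ possibilities. ∎

*Proof of Theorem 3.2.* Let $\mathcal G=\operatorname{im}\mathbf d\subset\mathbb R^E$. By Lemma A.3, $\mathcal G=\ker\mathbf d$ and $\mathbf d\mathbb Z^E=\mathcal Q$. We write $\propto$ for equality up to a nonzero factor independent of $m$.

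All operators below act on the continuous functions for which $\sup_y\int_{\mathcal G}|\Psi(x+y)|\,dx+\sup|\Psi|$ is finite. In this norm, shifts and multiplications by $e^{\mathrm ia\cdot x}$ are isometries, and $\mathcal I$ is continuous.

(i) *Unfolding.* The variable $\mathbf d\theta$ is uniform on the torus $\mathcal G/(\mathcal G\cap2\pi\mathbb Z^E)$. Insert Lemma 7.1 into (1.1), group the periodization indices $n\in\mathbb Z^E$ according to $q=\mathbf dn$, and rescale by $\sqrt b$. With $n_q$ any integer primitive of $q$,
$$
Z_\Lambda(\beta,m)\propto\sum_{q\in\mathcal Q}\mathcal I\Big(S_{2\pi\sqrt b\,n_q}\Big[\cos(m\cdot x/\sqrt b)\prod_ee^{W(x_e/\sqrt b)}\Phi_0(x_e)\Big]\Big).
$$
Put
$$
\lambda_1=\frac{\lambda_0}{4d},\qquad Y_0=I-\lambda_1\mathbf d^*\mathbf d,\qquad\mu=2\pi^2\lambda_1b .
$$
For $\tau\in D_0^E$ we have $\operatorname{Re}(Y_0+\operatorname{diag}\tau)\succeq\lambda_0I$. By Lemma 6.1, the hypothesis on $Y_0$ in Proposition 6.4 holds with some $R_1=R_1(d,V)\ge R_*$.

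Define $\Psi_0$ by (6.1). Then
$$
\prod_e\Phi_0(x_e)=\gamma_0^{|E|}e^{-\lambda_1|\mathbf dx|^2/2}\,\Psi_0(x).
$$
On $\mathcal G+2\pi\sqrt b\,n_q$, the exponential factor equals $e^{-\mu|q|^2}$. For any $\Psi$ in our space, $\mathcal I(S_{2\pi\sqrt b\,n}\Psi)$ is a bounded function of $\mathbf dn$. Lemma 7.2 therefore gives, for large $b$,
$$
Z_\Lambda(\beta,m)\propto\mathcal I\Big(\prod_\Gamma e^{z_\Gamma\mathsf C_\Gamma}\Big[\cos(m\cdot x/\sqrt b)\prod_ee^{W(x_e/\sqrt b)}\,\Psi_0\Big]\Big),
$$
where $\mathsf C_\Gamma$ is the magnetic charge with vector $2\pi\sqrt b\,n_\Gamma$.

(ii) *Factorization.* Apply Lemma A.2 to $W$ and to each function $z_\Gamma\cos\eta$. The resulting identities hold in the Wiener algebra, so they remain valid when $e^{\mathrm i\eta}$ is replaced by a shift. The scalar prefactors have a nonzero product, because $\sum_\Gamma|z_\Gamma|<\infty$. For $k\ge1$ we obtain:

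- electric charges with vectors $k\,\mathbf 1_e/\sqrt b$ and coefficients of modulus at most $2e^{-b}k^{-4M}$;
- magnetic charges with vectors $2\pi k\sqrt b\,n_\Gamma$ and coefficients of modulus at most $2|z_\Gamma|k^{-4M}$.

The product of an electric vector and a magnetic vector lies in $2\pi\mathbb Z$. All these charges therefore commute, with each other and with $\cos(m\cdot x/\sqrt b)$. Hence
$$
Z_\Lambda(\beta,m)\propto\mathcal I\Big(\cos(m\cdot x/\sqrt b)\prod_\alpha(1+z_\alpha\mathsf C_\alpha)\Psi_0\Big), \tag{7.3}
$$
and the product converges in operator norm.

(iii) *Smallness.* For any vector $a$, the matrix $aa^\top$ is at most $|a|^2$ times the coordinate projection onto its support. Using this and Lemma 7.2,
$$
\Big\|\sum_\alpha|z_\alpha|^{1/M}a_\alpha a_\alpha^\top\Big\|\le C\sum_{k\ge1}k^{-2}\Big(e^{-b/M}+b\sum_{\ell\ge1}C^\ell e^{-(\mu-\mu_0)\ell/M}\Big).
$$
The right side tends to zero as $b\to\infty$, and so does $\sup_\alpha|z_\alpha|$. Both bounds are independent of $\Lambda$. Choose $\beta_0$ and $\delta$ so that Lemma 7.1, the preceding steps and (6.2) are all valid on $\mathcal S$.

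Proposition 6.4 now applies to every finite subproduct in (7.3). Passing to the limit proves (b).

(iv) *Nonvanishing.* Suppose that $Z_\Lambda(\beta)=0$. By (b) and the symmetry $\theta\mapsto-\theta$,
$$
\int e^{\mathrm im\cdot\mathbf d\theta}\prod_ew((\mathbf d\theta)_e)\,d\theta=0\qquad\text{for all }m\in\mathbb Z^E.
$$
The function $\prod_e1/w(\eta_e)$ has an absolutely convergent Fourier series. Summing against its coefficients gives $\int1\,d\theta=0$, a contradiction. This proves (a). ∎

## Appendix A: Auxiliary Lemmas

**Lemma A.1 (Cosine as a Gaussian mixture).** *For $0<r\le1$ there is a complex measure $\omega_r$ on $\{|\tau|\le1,\ \operatorname{Re}\tau\ge-r\}$ such that*
$$
\cos X=\int e^{-\tau X^2/2}\,\omega_r(d\tau),\qquad\|\omega_r\|\le C/r,
$$
*with $C$ absolute.*

*Proof.* The series
$$
J(\sigma)=\sum_{n\ge0}\frac{(-2)^nn!}{(2n)!}\,\sigma^{-n-1}
$$
is holomorphic on $\mathbb C\setminus\{0\}$. Termwise integration around the origin gives
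$$
\cos\sqrt{2u}=\frac1{2\pi\mathrm i}\oint e^{\sigma u}J(\sigma)\,d\sigma .
$$
For $\operatorname{Re}\sigma>0$ we have $J(\sigma)=\int_0^\infty e^{-\sigma u}\cos\sqrt{2u}\,du$, so $|J|\le1/\operatorname{Re}\sigma$. Also, $J$ is bounded on the unit circle. Integrate over the boundary of $\{|\sigma|\le1,\ \operatorname{Re}\sigma\le r\}$, and set $\tau=-\sigma$ and $u=X^2/2$. ∎

**Lemma A.2 (Product form).** *There is an absolute $\epsilon>0$ with the following property. If $W$ is even and $2\pi$-periodic with $\|W\|_*\le\epsilon$, then*
$$
e^{W(\eta)}=e^{W_0+s}\prod_{k\ge1}(1+z_k\cos k\eta),\qquad\sum_kk^{4M}|z_k|\le2\|W\|_*,\qquad|s|\le\|W\|_* .
$$
*The product converges in the Wiener algebra of absolutely convergent Fourier series.*

*Proof.* Identify a sequence $z$ with the function $\sum_{k\ge1}z_k\cos k\eta$. Let $\mathcal N(z)$ be the nonconstant part of
$$
\sum_k\big[\log(1+z_k\cos k\eta)-z_k\cos k\eta\big].
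$$
We have $\|\cos^j(k\,\cdot)\|_*\le(jk)^{4M}$. On the ball $\|z\|_*\le2\epsilon$, the Lipschitz constant of $\mathcal N$ is therefore at most $\sum_{j\ge2}j^{4M}(2\epsilon)^{j-1}$, which is at most $1/2$ for small $\epsilon$. Thus $z\mapsto W-W_0-\mathcal N(z)$ has a fixed point with $\|z\|_*\le2\|W\|_*$. The omitted constant term is $O(\|z\|_*^2)$. Exponentiating proves the claim. ∎

The last lemma is standard; compare [11].

**Lemma A.3 (Poincaré lemma).** *Let $q$ be a closed $k$-cochain, $1\le k<d$, supported on interior cells of a box with sides at most $\ell$. Then $q=\mathbf dn$, where $n$ is supported on interior cells of the same box and $\|n\|_1\le d\ell\|q\|_1$. If $q$ is integer-valued, so is $n$.*

*Proof.* On an interval, let $h$ map a $1$-cochain to its partial sums at the interior vertices. Let $P$ move the total mass of a $1$-cochain to the last edge, and set $P=0$ on $0$-cochains. Then $\mathbf dh+h\mathbf d=I-P$. The $\ell^1$ operator norms of $h$ and $P$ are at most $\ell$ and $1$.

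The complex of the box is the tensor product of $d$ such complexes. With the usual signs for graded tensor products, the operator
$$
\mathsf h=\sum_{i=1}^dP^{\otimes(i-1)}\otimes h\otimes I^{\otimes(d-i)}
$$
satisfies $\mathbf d\mathsf h+\mathsf h\mathbf d=I-P^{\otimes d}$. The last term vanishes in degrees below $d$, so we may take $n=\mathsf hq$. ∎
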